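\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newenvironment{proof}{\par\noindent{\it Proof.}\ }{\hfill$\square$\par\medskip}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Det}{\operatorname{Det}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ver}{\operatorname{ver}}
\newcommand{\ad}{\operatorname{ad}^0}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\overline{\mathbb{Q}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ucal}{\mathcal{U}}
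\newcommand{\oo}{\mathfrak{o}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Non-abelian Congruences for Elliptic Curves at Eisenstein Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E/\Q$ be an elliptic curve with good reduction at an odd prime $p$ and a
rational $p$-isogeny. We prove that its $p$-adic $L$-functions over the
subfields of any Galois $p$-extension of $\Q$ are integral and satisfy the
M\"obius--Wall congruences. No assumption on $\mu$-invariants is needed. We
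deduce the existence of a non-commutative $p$-adic $L$-function on each even
branch with $\mu=0$ over $\Q$; there is always such a branch. For $p=3$ we prove
Kato's false Tate curve congruences modulo $3^{2n}$ unconditionally. The proofs
also allow surjective mod $p$ representations, so they cover every semistable
curve at every odd good ordinary prime.
\end{abstract}

\section{Introduction}\label{Intro}

Let $E/\Q$ be an elliptic curve with good ordinary reduction at an odd prime
$p$. Coates, Fukaya, Kato, Sujatha and Venjakob \cite{CFKSV} conjecture that the
values $L(E,\rho,1)$, for the Artin representations $\rho$ of a $p$-adic Lie
extension, are the determinants of one element of a localised Iwasawa algebra.
This forces strong congruences between abelian $p$-adic $L$-functions over
different fields. Kato \cite{Kato} wrote them down for the false Tate curve
extension. For the Tate motive over totally real fields, the corresponding
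congruences were proved by Ritter and Weiss \cite{RW} and by Kakde \cite{Kakde}.

Much less has been published for elliptic curves without complex multiplication.
Bouganis \cite{Bou} treated the first of Kato's congruences when $p=3$.
Delbourgo and Ward \cite{DW} obtained congruences of Kato's shape modulo
$p^{n+1}$, where $p^{2n}$ is predicted, and Ward \cite{Ward} extended this to
Hilbert modular forms of higher weight. Ward divides by Petersson norms, and
assumes that his form is congruent to no other form over any field of the tower.
He also gives an example, congruent to an Eisenstein series, in which the
congruences fail with these periods.

Our subject is this Eisenstein case, which includes the basic example $X_1(11)$
at $p=5$. We will show that the congruences hold in full once the periods are
suitable multiples of the N\'eron periods. Surjective residual representations
cost nothing extra, so throughout the paper we assume only the following.

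\medskip\noindent
\textit{Hypothesis (Im):} either $E[p]$ is reducible, or
$\Gal(\Q(E[p])/\Q)\cong\GL_2(\mathbb{F}_p)$.
\medskip

\noindent By a theorem of Serre, this holds whenever $E$ is semistable.

Fix an isomorphism $\mathbb{C}\cong\Qp$, and a finite set $S$ of primes
containing $p$ and the bad primes of $E$. Let $\alpha$ be the unit root of
$X^2-a_pX+p$, and put $\beta=p/\alpha$. For an Artin representation $\rho$ over
$\Q$, unramified outside $S$, define
\[
\Lcal(\rho)\;=\;\frac{\epsilon_p(\rho)}{\alpha^{f_p(\rho)}}\times
\frac{P_p(\rho,\alpha^{-1})}{P_p(\rho^\vee,\beta^{-1})}\times
\frac{L^S(E,\rho^\vee,1)}{\Omega_+^{d^+(\rho)}\,\Omega_-^{d^-(\rho)}} .
\]
Here $\epsilon_p$, $f_p$ and $P_p$ are the local epsilon factor at $s=0$, the
conductor exponent and the Euler polynomial. The integers $d^\pm(\rho)$ are the
multiplicities of $\pm1$ for complex conjugation, and $L^S$ omits the Euler
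factors at $S$. On characters of $\Z_p^\times$, the function $\Lcal$ is given by
the $S$-imprimitive Mazur--Swinnerton-Dyer measure, whose even and odd parts are
non-zero by Rohrlich's theorem. We take $\Omega_\pm$ to be rational multiples of
the real and imaginary N\'eron periods, such that \emph{each of these two parts
is integral and non-zero modulo $p$}. This fixes two constants over $\Q$, and no
further periods will be chosen.

Let $K$ be $\Q$ or an imaginary quadratic field. Let $M/K$ be a Galois pro-$p$
extension which is finite over the cyclotomic $\Z_p$-extension of $K$, with
$M/\Q$ unramified outside $S$. Put $G=\Gal(M/K)$, and let $\Gamma$ be its
cyclotomic quotient. Let $A$ be an abelian open normal subgroup of $G$ with fixed
field $KL$, where $L/\Q$ is a Galois $p$-extension. When $K=\Q$, every $M$ admits
such an $A$. Finally let $\omega$ be the Teichm\"uller character, and fix an
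integer $i$, which must be even if $K=\Q$.

\begin{theorem}\label{theorem1}
There is a finite unramified extension $\OO$ of $\Z_p$, and for each
$A\le V\le G$ an element $\Lcal_V\in\OO[[V^\ab]]$, such that
\[
\chi(\Lcal_V)=\Lcal\big(\omega^i\otimes\Ind_{M^V}^{\Q}\chi\big)
\]
for all finite-order characters $\chi$ of $V$. These elements satisfy the
M\"obius--Wall congruence
\[
\sum_{A\le V\le G}\mu(V/A)\,\ver^V_A(\Lcal_V)\;\equiv\;0
\mod \tr_{G/A}\OO[[A]].
\]
\end{theorem}

Here $\mu$ is the M\"obius function of the lattice of subgroups, and $\ver$ is
the transfer (see \S\ref{section2}). Let $\OO[[G]]_{\mathcal{S}}$ be the
localisation at the Ore set of \cite{CFKSV}, and let $\Acal(G)$ be its $p$-adic
completion. An Artin representation $\rho$ of $G$ gives a representation
$\tilde\rho$ of $\Acal(G)$ over $\Qp\otimes_\OO\Acal(\Gamma)$, sending $g$ to
$\rho(g)\bar g$.

\begin{theorem}\label{theorem2}
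Suppose that the image of $\Lcal_G$ in $\OO[[\Gamma]]$ is non-zero modulo $p$.
Then there is $y\in\Acal(G)^\times$ such that, for every Artin representation
$\rho$ of $G$, the element $\det\tilde\rho(y)$ lies in
$\Qp\otimes_\OO\OO[[\Gamma]]$ and has augmentation
$\Lcal(\omega^i\otimes\Ind_K^\Q\rho)$. If $G$ is the direct product of $\Gamma$
and a finite group, then $y$ can be chosen in $\OO[[G]]_{\mathcal{S}}^\times$.
\end{theorem}

Take $K=\Q$. By the choice of $\Omega_+$, the hypothesis holds for at least one
even $i$, and so for $i=0$ when $p=3$. It also holds for $i=0$ if $E[p]$ has a
constituent which is odd and unramified at $p$, by the vanishing theorem of
Greenberg and Vatsal \cite{GV} and the integrality theorem of Wuthrich
\cite{Wu}. The recent preprint \cite{LY} asserts the vanishing needed for $i=0$
at every Eisenstein prime; we do not use it.

Now let $p=3$, let $\Delta>1$ be a cube-free integer with prime factors in $S$,
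and put $K_n=\Q(\mu_{3^n})$. Let $\chi_n$ be a faithful character of
$\Gal(K_n(\sqrt[3^n]{\Delta})/K_n)$. Put $U^{(0)}=\Z_3^\times$, and
$U^{(n)}=1+3^n\Z_3$ for $n\ge1$. We write $N_{j,n}$ for the norm maps between the
Iwasawa algebras of these groups, and $\varphi$ for the map induced by cubing.

\begin{theorem}\label{theorem3}
There are elements $a_n\in\Z_3[[U^{(n)}]]$, invertible in
$\Z_3[[U^{(n)}]]_{\mathcal{S}}$, with
$\psi(a_n)=\Lcal(\Ind_{K_n}^\Q\chi_n\psi)$ for all finite-order $\psi$. For
every $n\ge1$ they satisfy Kato's congruence
\[
\prod_{1\le j\le n}N_{j,n}\left(\frac{a_j}{N_{0,j}(a_0)}\cdot
\frac{\varphi\circ N_{0,j-1}(a_0)}{\varphi(a_{j-1})}\right)^{3^j}
\equiv\,1\mod 3^{2n}.
\]
\end{theorem}

Let us be clear about what is not proved. We do not treat the false Tate curve
extension for $p\ge5$, or the division tower of $E$, and we do not compare $y$
with a Selmer group. When $G$ is not a direct product, $y$ lies only in the
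completed localisation.

The proof starts from Hida's form of the Rankin--Selberg method \cite{Hida}. The
Fourier coefficients of the kernel count fixed points of a Galois action, as the
Eisenstein coefficients do in \cite{RW,Kakde}; Bouganis \cite{Bou} used such
kernels for the false Tate curve. The difficulty is to project onto the base
change of $E$, over all the fields at once, without losing this property. We do
so with an explicit Hecke operator, the determinant of a Galois-equivariant system
of equations for a deformation space (\S\ref{section5}). It is modelled on Tate's
determinant for complete intersections \cite[Appendix]{MR}. At an Eisenstein
prime the Hecke algebras need not be Gorenstein, and we work with a graded ring
which sees all residual extension classes. The operator introduces an unknown
constant for each field. We compute the constant for $\Q$ by a residue argument
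(\S\ref{section6}), and the Artin formalism then controls the others
(\S\ref{section7}). A comparison of periods by non-vanishing modulo $p$ also
appears in Tilouine and Urban \cite{TU}. Modularity lifting is used only over
$\Q$.

\section{Burnside Families}\label{section2}

Put $Q=G/A=\Gal(L/\Q)$. The letters $V$ and $W$ will denote subgroups of $G$
containing $A$, or their images in $Q$.

Suppose we have abelian profinite groups $\Gcal_V$ with compatible conjugation
and transfer maps. Our examples are $V^\ab$ and $V^\ab\times V^\ab$. For
$V\le W$, extend the transfer to a ring homomorphism
$\ver^W_V:\OO[[\Gcal_W]]\to\OO[[\Gcal_V]]$, which acts on $\OO$ by raising
roots of unity to the power $[W:V]$. A \emph{family} is a conjugation-equivariant
collection of elements $x_V\in\OO[[\Gcal_V]]$. A family $x$ defined on the
subgroups of $W$ \emph{induces} the family
\[
V\;\longmapsto\sum_{g\in Q/W,\ g^{-1}Vg\subset W} g\cdot x_{g^{-1}Vg}.
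\]
For $u\in\OO[[\Gcal_W]]$, write $[W,u]$ for the family induced from
$(\ver^W_Vu)_V$. Sums of these will be called \emph{Burnside families}, after the
marks of the Burnside ring. They form a closed subring, by Mackey's formula and
compactness. They are preserved by induction, and by homomorphisms of the groups
$\Gcal_V$ which commute with conjugation and transfer.

We will often use the following \emph{counting principle}. Let $Z$ be a finite
$Q$-set, and attach equivariantly to each $z\in Z$ a Burnside family $x(z)$ for
its stabiliser. Then $V\mapsto\sum_{z\in Z^V}x(z)_V$ is Burnside, since each
orbit contributes an induced family. For example, $(c^{[Q:V]})_V$ is Burnside for
$c\in\Z_p$: count functions $Q\to\{1,\dots,c\}$ and use continuity.

When $\Gcal_V=V^\ab$, we make the same definitions with $\Acal(V^\ab)$ in place
of $\OO[[V^\ab]]$. Fix a central open subgroup $\Gamma_0\cong\Z_p$ of $G$ inside
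$A$, and put $R=\Acal(\Gamma_0)$. The rings $\Acal(G)$ and $\Acal(V^\ab)$ are
local, and are finite and free over $R$ with bases of group elements. The residue
field of $\Acal(G)$ is $k((\Gamma))=\operatorname{Frac}k[[\Gamma]]$, where
$k=\OO/p$. For $y\in\Acal(G)^\times$, let $\Det_V(y)\in\Acal(V^\ab)^\times$ be
the abelianised norm of $y$. It satisfies
$\tilde\chi(\Det_Vy)=\det\widetilde{\Ind\chi}(y)$.

\begin{lemma}\label{burnside}
Let $x=\sum_W[W,u_W]$ be a Burnside family, where $W$ runs over representatives
of the conjugacy classes and $u_W\in\Acal(W^\ab)$.
\begin{enumerate}
\item[(i)] The family $x$ determines, and is determined by, the classes of the
$u_W$ in the coinvariants under the normalisers $N(W)$.
\item[(ii)] If $x_G$ is a unit, then every $x_V$ is a unit and $x^{-1}$ is
Burnside.
\item[(iii)] We have $\sum_V\mu(V/A)\ver^V_A(x_V)=\tr_Q(u_A)$.
\end{enumerate}
Further, $\Det(y)$ is Burnside for every $y\in\Acal(G)^\times$.
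\end{lemma}

\begin{proof}
The family $[W,u]$ depends only on the class of $u$. It vanishes at $V$ unless
$V$ is subconjugate to $W$, and equals $\tr_{N(W)/W}(u)$ at $W$. The trace is
injective on the coinvariants of the permutation module $\Acal(W^\ab)$, so (i)
follows by descending induction.

If $W\ne G$, then $p$ divides $\#(Q/W)^V$. Hence $x_V$ and $x_G^{[G:V]}$ have
the same image in $k((\Gamma))$. The ring $\prod_V\Acal(V^\ab)$ is finite over
$R$, acting through the transfers, so it is integral over the ring of Burnside
families. This gives (ii). Part (iii) holds because $\sum_{V\le W}\mu(V/A)=0$
for $W\ne A$.

The last assertion is essentially the computation in \cite[\S2]{RW}. By (ii) and
continuity, we may assume that $y=\sum_{j}\zeta_jg_j$ is a finite sum, with roots
of unity $\zeta_j\in\OO$ and with repetitions allowed. The Leibniz expansion of
$\Det_V(y)$ is indexed by the functions $s$ on $V\backslash Q$ for which
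$q\mapsto qg_{s(q)}$ is a permutation. These are the $V$-fixed points of the
corresponding set for $A$. If $s$ is fixed by $W\ge V$, the definition of the
transfer shows that its term for $V$ is the transfer of its term for $W$. The
signs agree because $[W:V]$ is a power of an odd prime. Now apply the counting
principle.
\end{proof}

The proof of (i) also shows that if every $x_V$ lies in $\OO$, then the $u_W$ can
be chosen in $\OO$. Such a \emph{constant} Burnside family is therefore Burnside
for every system $\Gcal_V$.

\section{Convolutions of Hilbert Modular Forms}\label{section3}

Let $f$ be the newform of $E$, and let $F=F_V=L^V$. This field is totally real and
is reached from $\Q$ by cyclic steps, so $f$ has a cuspidal base change $\pi$ to
$F$. We write $\oo$ for rings of integers and $\dd$ for the different.

If $K$ is imaginary quadratic, put $K'=K$ and $\Gcal_V=V^\ab$. If $K=\Q$, put
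$K'=\Q\times\Q$ and $\Gcal_V=V^\ab\times V^\ab$, and fix an odd $j$ such that
the $\omega^j$-branch of the Mazur--Swinnerton-Dyer measure is non-zero modulo
$p$. Let $\chi$ be a Hecke character of $K'\otimes F$ obtained by multiplying a
finite-order character of $\Gcal_V$ by $\omega^i$, respectively by
$(\omega^i,\omega^j)$. Then $\sigma=\Ind\chi$ is a totally odd two-dimensional
representation over $F$. Put $\nu=(\det\sigma)^{-1}=(\chi|_F\,\eta_{K'})^{-1}$,
where $\eta_{K'}$ is the quadratic character of $K'\otimes F$.

A subscript $0$ will denote the product of the components at the places above
$S\setminus\{p\}$. Choose an integer $N_0$, supported on these primes, such that
$1+N_0\dd_0^{-1}$ is a group of principal units on which every $\nu$ is trivial,
for every $V$. Put $\Ucal=1+N_0\oo_0$. Then choose a sufficiently high power $N$
of $N_0$. Both choices are independent of $\chi$, because the characters of
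$\Gcal_V$ are tame away from $p$.

Let $\mathbf{e}_F=\mathbf{e}_\Q\circ\Tr$ be the standard additive character;
epsilon factors are taken with respect to its inverse. Put $a(y)=\mat y001$. For
a holomorphic form $\h$ of parallel weight $k$, write the finite part of its
Whittaker function at $a(y)$ as $|y|^{k/2}C(y,\h)$.

Let $\g$ be the weight one form in the automorphic representation attached to
$\sigma$ with
\[
C(y,\g)=\mathbf{1}_{\oo_p^\times}(y_p)\,\mathbf{1}_{\Ucal}(y_0)
\sum_{N\aaa=(y^S)}\chi(\aaa).
\]
Here $\aaa$ runs over integral ideals of $K'\otimes F$ prime to $S$. The form
exists because Kirillov models contain all compactly supported locally constant
functions. Let $\EE$ be the holomorphic weight one Eisenstein series attached to
the section
\[
f_\Phi(x)=\nu(\det x)|\det x|^{1/2}\int\Phi((0,t)x)\,\nu(t)|t|\,d^\times t ,
\qquad\Phi=\Phi_1\otimes\Phi_2 .
\]
We take the usual data outside $S$. At $p$ we take
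$\Phi_1=\nu^{-1}\mathbf{1}_{\oo^\times}$ and $\hat\Phi_2=\mathbf{1}_\oo$. At the
other places of $S$ we give $\Ucal$ volume one, and take
$\Phi_1=\mathbf{1}_{N\oo}$ and
$\hat\Phi_2(b)=\mathbf{e}_F(-b)\mathbf{1}_{\oo}(N_0b)$; thus $\Phi_2$ is a
multiple of $\mathbf{1}_{1+N_0\dd^{-1}}$. The local coefficient of $\EE$ is
$\int\Phi_1(u)\hat\Phi_2(y/u)\nu(u)\,d^\times u$, so
\[
C(y,\EE)=\mathbf{1}_{\oo_p}(y_p)\sum_{\cc\mid(y^S)}\nu(\cc)
\sum_{\substack{u\in F_0^\times/\Ucal\\ u\in N\oo_0,\ N_0y_0/u\in\oo_0}}
\nu(u)\,\mathbf{e}_F(-y_0/u).
\]
Our kernel is
\[
\h_\chi=\sum_{y\in\oo_0^\times/\Ucal}a(y)\cdot(\g\,\EE).
\]
It has weight two and trivial central character, and its level away from $p$ is
independent of $\chi$. Let $e=\lim U_p^{n!}$ be the ordinary projector. Then
$e\h_\chi$ has Iwahori level at $p$. Since $\g$ is compactly supported in the
Kirillov model at $p$, the constant terms of $\h_\chi$ vanish at all cusps
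unramified at $p$. This implies that $e\h_\chi$ is cuspidal
\cite[Theorem 5.1]{DK}. Write $\mathrm{pr}_\pi$ for the projection to $\pi$.

\begin{prop}\label{rankin}
There is a constant $c_V$, independent of $K'$ and $\chi$, such that
\[
C(1,\mathrm{pr}_\pi\,e\h_\chi)=c_V\,\Lcal(\Ind_F^\Q\sigma).
\]
If $f^N=\sum_{(n,N)=1}a_nq^n$, then up to a $p$-adic unit
\[
c_G=\frac{\Omega_+\Omega_-}
{(2\pi)^2\,(1-\alpha^{-2})\,\langle f^N,f^N\rangle_{\Gamma_0(N)}} .
\]
\end{prop}

\begin{proof}
For $n=(n_\p)_{\p|p}$, let $\phi_n\in\pi$ be the holomorphic vector which is new
outside $S$ and has Kirillov function $\mathbf{1}_{\varpi^{n_\p}\oo^\times}$ at
$\p$ and $\mathbf{1}_{\oo^\times}$ at the other places of $S$. The inner product
in a Kirillov model is that of $L^2(F_v^\times)$, so
\[
|\varpi^n|\,C(\varpi^n,\mathrm{pr}_\pi\h_\chi)=[\oo_0^\times:\Ucal]\,
\langle\g\EE,\phi_n\rangle/\langle\phi_0,\phi_0\rangle .
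\]
We unfold the numerator into the local integrals of
$\overline{W}_{\phi_n}W_\g f_\Phi$, as in \cite{Jac}. The finite places outside
$S$ give $L^S(E/F,\sigma^\vee,1)$, and the infinite places give a constant.

At the places of $S$ not above $p$, the section $f_\Phi$ is supported on
$B\cdot K_0(N)$, where $B$ is the Borel subgroup. For large $N$ all three vectors
are fixed by the lower unipotent matrices in $K_0(N)$. The integral is therefore
$f_\Phi(1)\operatorname{vol}K_0(N)/[\oo_0^\times:\Ucal]$, which does not depend
on $\chi$.

At $\p|p$, put $q=N\p$ and $w=\mat0{-1}10$, and let $\alpha_\p,\beta_\p$ be the
Hecke roots. The section is supported on the big cell, where $f_\Phi(w\mat1x01)$
is a constant multiple of $\mathbf{1}_{\dd^{-1}}(x)$. Put
$\mathsf{G}_r=\nu(\varpi^r)W_\g(a(\varpi^r)w)$ and
$\mathsf{F}_r=\overline{W}_{\phi_0}(a(\varpi^r)w)$. The local integral is a
constant times $\sum_r\mathsf{F}_{r+n}\mathsf{G}_rq^{r/2}$, and the local
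functional equations read
\[
\sum_r\mathsf{G}_r\,q^{r(s-1/2)}=\gamma(s,\sigma_\p),\qquad
\sum_r\mathsf{F}_r\,q^{r(s-1/2)}=\gamma(s,\pi_\p).
\]
By partial fractions,
$\mathsf{F}_r=\mathsf{A}(\alpha_\p/q)^r+\mathsf{B}(\beta_\p/q)^r$ for large $r$.
For large $n$ we obtain
\[
q^n\sum_r\mathsf{F}_{r+n}\mathsf{G}_rq^{r/2}
=\mathsf{A}\,\alpha_\p^n\,\gamma(s_\alpha,\sigma_\p)
+\mathsf{B}\,\beta_\p^n\,\gamma(s_\beta,\sigma_\p),
\]
where $p^{s_\alpha}=\alpha$ and $p^{s_\beta}=\beta$. The ordinary projector
leaves $\mathsf{A}\gamma(s_\alpha,\sigma_\p)$. Now $\gamma(s_\alpha,\rho)$ is
exactly the factor at $p$ in $\Lcal(\rho)$, and gamma factors are inductive up to
a constant depending only on the fields and the dimension. This proves the first
assertion.

Let $F=\Q$. The infinite place gives $(2\pi)^{-2}$ up to powers of $2$ and
$\sqrt{-1}$, and $f_\Phi(1)=N_0$ at the primes of $N$. At $p$ the support of the
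section has volume $p/(p+1)$. Moreover
\[
\mathsf{A}=\frac{(1-\alpha^2p^{-2})(1-p^{-1})}{1-\beta/\alpha},\qquad
\frac{\langle\phi_0,\phi_0\rangle}
{\operatorname{vol}K_0(N)\,\langle f^N,f^N\rangle_{\Gamma_0(N)}}
=\frac{(1-\alpha^2p^{-2})(1-\alpha^{-2})(1-p^{-1})}{1+p^{-1}} .
\]
Since $1-\beta/\alpha$ is a unit, the formula for $c_G$ follows.
\end{proof}

\section{Fourier Expansions}\label{section4}

Fix a level away from $p$ which is stable under $Q$ and deep enough for all the
$\h_\chi$ and for $\Gamma_0(N)$. Consider the ordinary cusp forms over $F_V$ of
this level, with weight two, trivial central character and Iwahori level at $p$.
Let $\mathbb{T}_V$ be the $\Z_p$-algebra spanned by the Hecke operators at ideals
prime to $N$, including the $U_\p$. It is reduced, and we regard its elements as
functions on the finite set of eigensystems.

Let $\nn$ be a $V$-stable integral ideal of $L$, prime to $N$. If $\nn$ comes
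from an ideal $\nn'$ of $F_V$, put
$T_V(\nn)=\alpha^{-\ord_pN\nn'}\,T(\nn')$. Otherwise put $T_V(\nn)=0$; this can
happen only when $p$ ramifies in $L$. Call a family
$(t_V)\in\prod\mathbb{T}_V$ \emph{admissible} if it lies in the closed
$\Z_p$-span of the families induced from
\[
V\mapsto c^{[W:V]}\,T_V(\nn)\qquad(c\in\Z_p,\ \ \nn\text{ stable under }W).
\]

\begin{prop}\label{fourier}
There are $\Z_p$-linear maps $\lambda_V:\mathbb{T}_V\to\OO[[\Gcal_V]]$ such that
$\lambda_V(T)$ specialises to $C(1,Te\h_\chi)$ at each character. If $(t_V)$ is
admissible, then $(\lambda_V(t_V))$ is Burnside.
\end{prop}

\begin{proof}
Let $\nn$ be an ideal of $F_V$, prime to $N$ and divisible by $p$. The constant
terms do not contribute to $C(\nn,\h_\chi)$, because $\g$ has been depleted at
$p$. Hence
\[
C(\nn,\h_\chi)=\sum_{y\in\oo_0^\times/\Ucal}\
\sum_{\substack{\xi_1+\xi_2=1\\ \xi_1,\xi_2\gg0}}
C(\xi_1y\nn,\g)\,C(\xi_2y\nn,\EE).
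\]
By the formulae of \S\ref{section3}, this is a sum over a finite set $Z_V(\nn)$
of tuples $(y,\xi_1,\xi_2,\aaa,\cc,u)$. The summand is
\begin{equation}\label{summand}
\chi(\aaa)\,(\chi\eta_{K'})^{-1}(\cc u)\,\mathbf{e}_F(-\xi_2y/u),
\end{equation}
which is the specialisation of an element of $\Gcal_V$ multiplied by a root of
unity in $\OO=\Z_p[\mu_{N_0}]$. Replacing $\nn$ by $\nn p^{n!}$ and passing to
the limit defines $\lambda_V$. It is well defined because characters separate the
elements of $\OO[[\Gcal_V]]$.

Now let $\nn$ be a $W$-stable ideal of $L$, divisible by $p$, so that $W$ acts
on $Z_A(\nn)$. Suppose that a tuple is fixed by $V$. Then $\xi_1\in F_V$, and
$\xi_1\nn$ is prime to $p$, so $\nn$ comes from $F_V$. The ideals $\aaa$ and
$\cc$ descend because they are prime to $S$. The classes $y$ and $u$ descend
because $\Ucal$ has order prime to $p$. Thus $Z_A(\nn)^V$ is empty if $\nn$ does
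not come from $F_V$, and equals $Z_V(\nn)$ otherwise. The transfer corresponds to
the inclusion of ideles, and the additive character is raised to the power of the
degree. So the elements \eqref{summand} are compatible with $\ver$, and the
counting principle applies. The normalising power of $\alpha$ has the form
$c^{[W':V]}$ on the subgroups of each stabiliser $W'$, so it does no harm.
\end{proof}

We will need a supply of admissible families. Each eigensystem $g$ over $F_V$ has
an irreducible Galois representation $\rho_g$, whose determinant is the
cyclotomic character $\varepsilon$. At $\p|p$ it has an unramified quotient on
which arithmetic Frobenius acts by $U_\p$ \cite{Wi88}. Let $\gamma$ be an element
of the Galois group over $F_W$ of the maximal extension unramified outside $S$.
For $V\le W$ put
\[
\Tr_V(\gamma)(g)=\prod\tr\rho_g(s\gamma^ls^{-1}).
\]
The product runs over the cycles of $\gamma$ on $V\backslash W$, where $l$ is the
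length of the cycle and $s$ represents one of its points. A \emph{trace family}
is a linear combination of families induced from
$V\mapsto c^{[W:V]}\Tr_V(\gamma_1)\cdots\Tr_V(\gamma_r)$. Trace families form a
ring, by Mackey's formula.

If $\gamma$ is the Frobenius of a prime $\mathfrak{l}$ of $F_W$, then
$\Tr_V(\gamma)=T_V(\mathfrak{l})$. By Chebotarev's theorem we may approximate
$\gamma_1,\dots,\gamma_r$ using distinct primes. It follows that \emph{the
product of a trace family for $W$ with $(T_V(\kk))_V$ is admissible for $W$, for
any $W$-stable ideal $\kk$ supported at $p$.}

\section{Hecke Operators from Galois Deformations}\label{section5}

\begin{theorem}\label{operator}
There is an admissible family $(t_V)$ such that $t_V$ vanishes on every
eigensystem except the base change of $f$, and $t_G(f)$ is a unit multiple of the
Jacobian $J$ defined after Lemma \ref{count}.
\end{theorem}

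The proof occupies this section. Let $\Pi$ be the Galois group over $\Q$ of the
maximal pro-$p$ extension of $\Q(E[p])$ unramified outside $S$. It is
topologically finitely generated and surjects onto $Q$. Let $I\subset D\subset\Pi$
be the inertia and decomposition groups at $p$, and choose $\tau\in I$ of order
$p-1$. Choose a basis of the rational Tate module in which $\rho_E(D)$ is upper
triangular and $\rho_E(\tau)=\operatorname{diag}(\omega(\tau),1)$. Scale it so
that the lower left entries of $\rho_E$ generate $\Z_p$. Then $\rho_E$ is
integral. Let $\bar\rho$ be its reduction in the surjective case, and the
diagonal part of its reduction in the reducible case.

Choose generators $\tau,x_1,\dots,x_n$ of $\Pi$ with the following properties.
The elements $\tau,x_1,\dots,x_m$ generate $D$; the element $x_1$ is a Frobenius;
and $\tau,x_2,\dots,x_m$ normally generate $I$ in $D$. Every $\rho_E(x_r)$ has
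unit diagonal entries, and $\rho_E(x_n)$ has a unit lower left entry. Thus
$\rho_E(x_r)$ is proportional to a matrix $M_r^0=\mat1{b_r^0}{c_r^0}{d_r^0}$.
Let $\mathcal{F}$ be the free profinite group on these generators, and let
$\mathcal{R}$ be the kernel of $\mathcal{F}\to\Pi$.

Form the graph with vertex set $V\backslash Q$ and with an edge $e=(q,r)$ from
$q$ to $q'=qx_r$, for each $q$ and $r$. Put
\[
P_V=\Z_p[b_e,c_e,d_e^{\pm1}],\qquad M_e=\mat1{b_e}{c_e}{d_e}.
\]
Grade $P_V$ by the free abelian group on the vertices, giving $b_e,c_e,d_e$ the
degrees $-[q']$, $[q]$ and $[q]-[q']$. The constant point $\bar\rho$ defines a
maximal ideal of the degree zero subring. Let $\hat P_V$ be obtained by extending
scalars to the completion of that subring. Each graded piece of $\hat P_V$ is a
finite module over this completion, and hence profinite. So multiplication along
paths, with $\tau$ acting by $\rho_E(\tau)$, defines a matrix
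\[
M(q,w)=\mat{\mathsf{a}(q,w)}{\mathsf{b}(q,w)}{\mathsf{c}(q,w)}{\mathsf{d}(q,w)}
\]
with homogeneous entries, for every $w\in\mathcal{F}$.

First take $V=G$, where there is a single vertex. Let $\mathcal{I}\subset\hat P_G$
be the ideal generated by
\begin{equation}\label{equations}
\mathsf{b}(w),\ \mathsf{c}(w),\ \mathsf{d}(w)-\mathsf{a}(w)\ \ (w\in\mathcal{R});
\qquad c_r\ \ (r\le m);\qquad d_r-d_r^0\ \ (2\le r\le m).
\end{equation}
We call the last group the \emph{weight equations}.

\begin{lemma}\label{count}
The ideal $\mathcal{I}$ is generated by $3n-1$ of the elements \eqref{equations}.
\end{lemma}

\begin{proof}
The orbit of $\bar\rho$ is the only closed $\mathbb{G}_m$-orbit over the maximal
ideal. So a finite graded module which vanishes at $\bar\rho$ is zero, and we may
complete at $\bar\rho$. There $\hat P_G$ becomes a power series ring in $3n$
variables. Its quotient by $\mathcal{I}$ classifies the ordinary lifts of
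$\bar\rho$ with determinant $\varepsilon$ and with $\tau$ diagonal. The ring of
all ordinary lifts with this determinant is a power series ring in two variables
over it. Call the number of variables minus the number of relations the
\emph{excess} of a presentation. We must show that the latter ring has excess at
least $3$.

This is the usual count (compare \cite[\S4.1]{Kisin}), which does not require
irreducibility. The local ring of ordinary lifts has excess at least $4$. The
unramified character gives $1$, the extension class gives $h^1-h^2=1$, and the
framing gives $2$. Next, $S$ contains a prime other than $p$, so Poitou--Tate
duality shows that $H^2(G_{\Q,S},\ad\bar\rho)\to H^2(\Q_p,\ad\bar\rho)$ is
surjective. Present the global lifting ring over the unrestricted local one. The
variables are counted by the kernel of restriction on $1$-cocycles. The relations
are bounded by its cokernel together with the kernel on $H^2$. By the Euler
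characteristic formulae, $\dim Z^1-h^2$ is $5$ globally and $6$ locally. The
relative excess is therefore at least $-1$.
\end{proof}

Fix such generators $s_1,\dots,s_{3n-1}$. Let $J\in\Z_p$ be their Jacobian
determinant at the point $M^0$, with respect to the variables other than $c_n$.

Return to a general $V$. Put $v_q=c_{(q,n)}/c_n^0$, and for $e=(q,r)$ define
\[
Y_e^{b}=v_q(b_ev_{q'}-b_r^0),\qquad Y_e^{c}=c_e-c_r^0v_q,\qquad
Y_e^{d}=d_ev_{q'}-d_r^0v_q .
\]
These have degree $[q]$, and $Y^c_{(q,n)}=0$. At an Eisenstein prime we may not
invert the $v_q$, and the next lemma is what allows us to avoid doing so.

\begin{lemma}\label{ideal}
For $w\in\mathcal{R}$, the elements $v_q^2\,\mathsf{b}(q,w)$, $\mathsf{c}(q,w)$
and $v_q(\mathsf{d}-\mathsf{a})(q,w)$ lie in the ideal generated by the $Y$'s.
\end{lemma}

\begin{proof}
Work modulo this ideal. The graph is connected, so all the $v_q$ generate the
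same ideal, and this ideal contains the $c_e$. Let $\mathcal{N}$ be the set of
matrices with second row zero and first row annihilated by the $v_q$. It is
stable under right multiplication, and under left multiplication by $M_e^{\pm1}$
and $\rho_E(\tau)$. Put $\phi_q=\operatorname{diag}(1,v_q)$. Then
$M_e\phi_{q'}-\phi_qM_r^0\in\mathcal{N}$. By induction on the length of a word,
and by continuity,
\[
M(q,w)\phi_{qw}-\phi_qM^0(w)\in\mathcal{N}\qquad(w\in\mathcal{F}).
\]
For $w\in\mathcal{R}$ we have $qw=q$ and $M^0(w)$ is scalar. Comparing entries
gives the lemma.
\end{proof}

Let $\Sigma$ consist of $1$ and the indices $r$ of the weight equations among the
$s_l$. Each remaining $s_l$ gives an equation of degree $[q]$ at every vertex $q$:
it is either $c_{(q,r)}=Y^c_{(q,r)}$, or one of the elements in Lemma
\ref{ideal}. Write each of these as a combination of the $Y$'s with homogeneous
coefficients. We make this choice for $V=A$ at one vertex, translate it by $Q$,
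and project it to $\hat P_V$ for every $V$. For $r\in\Sigma$, we then replace
$Y^d_{(q,r)}$ by the linear form $d_ev_{q'}-d_r^0v_q$ in the $v$'s.

The result is a linear system whose unknowns are the $v_q$ and the remaining
$Y$'s. It has $3n-\#\Sigma$ equations and $3n-\#\Sigma$ unknowns at each vertex
$q$, all of degree $[q]$. Let $\MM_V$ be its matrix, so that $\det\MM_V$ has
degree zero. By approximating the coefficients in the original choice, we write
$\MM_V$ as a limit of matrices of the same kind with entries in $P_V$.

This determinant has a trivial zero for each prime above $p$, which we now remove.
Call an edge \emph{local} if $r\le m$. The components of the local subgraph
correspond to the primes $\p|p$ of $F_V$. To a closed local path attach its
\emph{holonomy} $\prod(d_e/d_r^0)^{\pm1}$. Let $\bar P_V$ be the quotient of $P_V$
in which the holonomy is $1$ on every closed local path having total exponent
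zero in $x_1$. This is again a polynomial ring over a Laurent polynomial ring. In
it, all holonomies on the component $\p$ are powers of a single monomial $H_\p$,
coming from a path whose exponent in $x_1$ is the residue degree of $\p$.

Choose a rooted spanning tree in each local component. Replace the unknowns $v_q$
by the forms $Y_e^d$ on the edges of the trees, together with
$(1-H_\p)v_{\mathrm{root}}$. Over $\bar P_V$, every local $Y_e^d$ is a linear
combination of these new unknowns. The change of unknowns has determinant
$\prod(1-H_\p)$ times a unit. So for each polynomial approximation we have
\begin{equation}\label{deft}
\det\MM_V=t_V\prod_{\p|p}(1-H_\p)\qquad\text{with }t_V\in\bar P_V,
\end{equation}
where $t_V$ is, up to a unit, the determinant of the system in the new unknowns.

We now evaluate $t_V$ on eigensystems. Call $g$ \emph{congruent} if $\rho_g$ has a
lattice with reduction $\bar\rho$ over $F_V$; equivalently, if the residual traces
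agree. For such a $g$, choose coset representatives $s(q)\in\Pi$ and put
\[
\hat M(q,x)=B_q^{-1}\,\rho_g\big(s(q)\,x\,s(qx)^{-1}\big)\,B_{qx}.
\]
Here the $B_q$ lift $\bar\rho(s(q))$, and are chosen so that
$\hat M(q,\tau)=\rho_E(\tau)$. Dividing $\hat M_e=\hat M(q,x_r)$ by its upper left
entry gives a point of $\hat P_V$. The values of degree zero elements at this
point depend only on $g$.

All our equations hold at this point; for $c_{(q,r)}$ this is because the ordinary
line is the $\omega(\tau)$-eigenline. The holonomy of a closed local path is the
ratio of the diagonal characters of $\rho_g$, divided by the same ratio for
$\rho_E$. Hence the point factors through $\bar P_V$, and
\begin{equation}\label{holonomy}
H_\p(g)=(U_\p/\alpha_\p)^2=T_V(\p^2)(g).
\end{equation}
Define $t_V(g)$ as the limit of the values of the approximations, and put
$t_V(g)=0$ if $g$ is not congruent.

Suppose that $t_V(g)\neq0$. By Cramer's rule, all the $Y$'s vanish at $g$. If the
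$v_q$ were zero, then all $c_e$ would vanish and $\rho_g$ would be reducible. So
they are non-zero, and $M_e=\phi_qM_r^0\phi_{q'}^{-1}$. Thus $\rho_g$ is the twist
of $\rho_E$ by a residually trivial character. Its square is trivial by
determinants, so $g$ is the base change of $f$.

When $V=G$, the $Y$'s are coordinates on the slice $v=1$, centred at $M^0$. The
weight equations are among these coordinates, and $(1-H_p)v$ is a unit multiple of
$Y_1^d$. Therefore $t_G(f)$ is a unit multiple of $J$.

It remains to prove admissibility. For a monomial $\mm\in P_W$ and $V\le W$, let
$\mm_V\in P_V$ be obtained by replacing the variable on each edge by the product
of the corresponding variables on the edges above it.

\begin{lemma}\label{traces}
(i) If $\mm$ has degree zero, then on congruent eigensystems $(\mm_V)_{V\le W}$ is
a limit of trace families.
(ii) The indicator function of the congruent eigensystems is a limit of trace
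families.
\end{lemma}

\begin{proof}
(i) Write $\hat a,\hat b,\hat c,\hat d$ for the entries of $\hat M_e$. Then $\mm$
is a monomial in $\hat a^{\pm1},\hat b,\hat c,\hat d^{\pm1}$, which is invariant
under diagonal changes of the frames $B_q$. Put
$u_e=\hat a\,(\hat M_e^{-1})_{11}=\hat a\hat d/\det\hat M_e$, an invariant unit.
We have $\hat a^{-1}=(\hat M_e^{-1})_{11}/u_e$ and
$\hat d^{-1}=(\hat M_e^{-1})_{22}/u_e$, while $u_e^{-1}=\lim u_e^{l!-1}$. So we
may assume that $\mm$ is an invariant monomial in the entries of the
$\hat M_e^{\pm1}$, with non-negative exponents.

Regard each entry as an arrow between two of the points $(q,1),(q,2)$. Invariance
means that each point has as many arrows entering as leaving, so the arrows
decompose into closed paths. The product along such a path is the trace of a
product of matrices $\hat M_e^{\pm1}$ with diagonal idempotents inserted, and
$\mm_V$ is the product of the traces along the lifted paths. Each idempotent is a
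$\Z_p$-linear combination of $1$ and $\rho_E(\tau)$. Expand at every lifted
position. The terms are indexed by the $V$-invariant functions from a finite free
$W$-set to $\{1,\tau\}$. A function with stabiliser $W'$ contributes
$c^{[W':V]}\prod\Tr_V(\gamma_l)$, where the $\gamma_l$ are its closed paths at
level $W'$. Summing over orbits gives a trace family.

(ii) Let $g$ be a non-congruent eigensystem over some $F_V$. Its residual trace
differs from that of $\rho_E$ at some $\gamma$ fixing $L$. Indeed, Brauer
characters depend only on elements of order prime to $p$, and $Q$ is a $p$-group.
Choose $\Theta\in\Z[X]$ which is a unit at $\tr\rho_E(\gamma)$ and a non-unit at
$\tr\rho_g(\gamma)$. Expanding as in (i), we see that
\[
V\mapsto\prod_{q\in V\backslash Q}\Theta\big(\tr\rho(s(q)\gamma s(q)^{-1})\big)
\]
is a trace family. It is a unit at all congruent eigensystems, and a non-unit at
$g$. Multiply these families over the finitely many $g$, raise to the power $l!$,
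and let $l\to\infty$.
\end{proof}

Fix one polynomial approximation. As in the proof of Lemma \ref{burnside}, the
Leibniz expansion of $\det\MM_V$ into monomials is indexed by $Z^V$, for a finite
$Q$-set $Z$. An element $z$ with stabiliser $W$ contributes
$\pm c(z)^{[W:V]}\mm(z)_V$, where $\mm(z)\in P_W$ has degree zero.

For each prime $\PP|p$ of $L$, let $\deg_\PP$ of a monomial be the total exponent
of the variables $d_{(q,1)}$ on the component $\PP$ in its lift to $P_A$. This is
well defined on $\bar P_V$. For an ideal $\kk=\prod\p^{k_\p}$ of $F_V$, we have
$\deg_\PP\prod H_\p^{k_\p}=f_L\ord_\PP\kk$, where $f_L$ is the residue degree of
$p$ in $L$. In \eqref{deft}, expand each $(1-H_\p)^{-1}$ as a geometric series.
Since $t_V$ is a Laurent polynomial, we may discard the monomials with some
$\deg_\PP>B$, for a large $B$ independent of $V$.

Let $Z'$ be the finite $Q$-set of pairs $(z,\kk)$, where $\kk$ is an integral
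ideal of $L$ supported at $p$ and $\deg_\PP\mm(z)+f_L\ord_\PP\kk\le B$ for all
$\PP$. Ramification indices are odd, so $\kk^2$ comes from $F_V$ only if $\kk$
does. By \eqref{holonomy},
\[
t_V=\sum_{(z,\kk)\in Z'^V}\pm\,c(z)^{[W:V]}\,\mm(z)_V\,T_V(\kk^2)
\]
on congruent eigensystems. Lemma \ref{traces} and the last sentence of
\S\ref{section4} show that its extension by zero is admissible. Passing to the
limit proves Theorem \ref{operator}.

\medskip
Put $\theta_V=\lambda_V(t_V)$. Let $\kappa_V$ be the product of $c_V$ with the
value of $t_V$ at the base change of $f$. We have now shown that
\begin{equation}\label{theta}
(\theta_V)\text{ is Burnside, and }\theta_V\text{ specialises to }
\kappa_V\,\Lcal(\Ind_{F_V}^\Q\sigma).
\end{equation}
The constants $\kappa_V$ depend on $L$, $S$, $N_0$ and $N$, but not on $K'$, $M$
or $i$.

\section{Integrality of the Period over $\Q$}\label{section6}

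\begin{prop}\label{unit}
The constant $\kappa_G$ lies in $\OO^\times$.
\end{prop}

We first show that $t_G$ is not divisible by $p$, and then compare with modular
symbols.

\begin{lemma}\label{residue}
For large $N$, there is an ordinary form $h\in S_2(\Gamma_0(Np))$, with
coefficients in $\Z_p$ supported on integers prime to $N$, such that $a_1(t_Gh)$
is a unit.
\end{lemma}

\begin{proof}
Let $\mathcal{P}$ be the Proj of the part of $P_G$ of non-negative degree. It is
the quotient of $\{c\ne0\}$ by $\mathbb{G}_m$, and is smooth over $\Z_p$ of
relative dimension $3n-1$. Let $X$ be the corresponding Proj for
$\hat P_G/\mathcal{I}$. Projective moduli of this kind are studied in \cite{WE}.

We quote the following facts. In the reducible case they are due to Skinner and
Wiles \cite{SW}, in the form given by Pan \cite[\S5.1]{Pan}; our residual
characters are distinct on inertia at $p$, as required there. In the surjective
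case they are due to Wiles, Taylor and Diamond (see \cite{Dia}), for the ordinary
deformation ring.
\begin{enumerate}
\item[(a)] The universal ring of ordinary pseudo-deformations of $\tr\bar\rho$,
unramified outside $S$, with determinant $\varepsilon$ and with characters
$\varepsilon$ and $1$ on inertia at $p$, is finite over $\Z_p$.
\item[(b)] Every irreducible ordinary representation over $\Qp$ with such a trace
is modular.
\end{enumerate}
The degree zero part $R_0$ of $\hat P_G/\mathcal{I}$ is topologically generated by
traces, by the proof of Lemma \ref{traces}. By (a) it is finite over $\Z_p$. So
$X$ is a closed subscheme of $\mathcal{P}$, proper over $\Z_p$.

Every $\Qp$-point of $X$ is irreducible. Otherwise it would give a non-zero class
in $H^1(G_{\Q,S},\xi\varepsilon^{-1})$, with $\xi$ of finite order. This class
would be trivial at $p$, and at the other places by the local Euler characteristic
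formula. Soul\'e's theorem $H^2(G_{\Q,S},\xi^{-1}\varepsilon^2)=0$ and duality
exclude this. So each point $x$ is modular by (b).

The tangent space at $x$ consists of ordinary, hence semistable, deformations. It
therefore lies in $H^1_g(\Q,\ad\rho_x)=H^1_f(\Q,\ad\rho_x)$. This group vanishes
unless the form has complex multiplication by a subfield of $\Q(\mu_{p^\infty})$
\cite[\S5]{NT}, and such forms of weight two are not ordinary. Hence $X_{\Q_p}$ is
finite and reduced, and $J\ne0$.

Let $\delta$ be the sum of the degrees of the $s_l$. We claim that $v^\delta$ is
regular. In the surjective case $v$ is invertible. In the reducible case, let
$n_1,n_0,n_{-1}$ count the equations of each degree. The quotient of $R_0$ by the
products $b_rc_{r'}$ is non-zero and finite over $\Z_p$, and it is defined by $n_0$
equations in $n$ variables. So $n_0\ge n$. This quotient has a $\Z_p$-point, given
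by the Teichm\"uller lift of the constituent of $\bar\rho$ unramified at $p$.
Over that point, with $b=0$, our equations reduce to $n_1$ linear forms in $c$.
They have no non-zero solution, so $n_1\ge n$. Hence $n_{-1}\le n-1$ and
$\delta=n_1-n_{-1}>0$.

Let $\Omega$ be the contraction of $\bigwedge_r db_r\wedge dc_r\wedge dd_r$ with
the Euler vector field. For $T\in R_0$, the generalised fraction
$Tv^\delta\Omega/(s_1,\dots,s_{3n-1})$ defines a class in
$H^{3n-1}_X(\mathcal{P},\omega_{\mathcal{P}/\Z_p})$. The completion used to define
the $s_l$ does not change this group. Since $X$ is proper, Grothendieck's trace map
sends the class into $\Z_p$, and after inverting $p$ the trace is the sum of the
residues \cite{Har}. We conclude that
\[
\sum_{x\in X(\Qp)}\mathrm{res}_x\cdot T(x)\in\Z_p\quad\text{for all }T\in R_0,
\]
where $\mathrm{res}_x$ is independent of $T$, and is a unit times $1/J$ at the
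point $\rho_E$.

Let $g_x$ be the ordinary eigenform attached to $x$, with the coefficients not
prime to $N$ removed. For large $N$ these forms have level $Np$. Their
coefficients are the values at $x$ of elements of $R_0$, so
$h=\sum_x\mathrm{res}_x\,g_x$ is integral. Finally
$a_1(t_Gh)=t_G(f)\,\mathrm{res}_{\rho_E}$ is a unit.
\end{proof}

Let $\phi^\pm:\mathbb{P}^1(\Q)\to\Q$ be the even and odd parts of
$x\mapsto\int_\infty^x2\pi\sqrt{-1}f^N dz$, divided by $\Omega_\pm$. The use of
$p$-power denominators in the next lemma goes back to Kim and Sun \cite{KS}.

\begin{lemma}\label{symbols}
We have $\phi^\pm(\gamma\infty)\in\Z_p$ for all $\gamma\in\Gamma_0(N)$.
\end{lemma}

\begin{proof}
Write $\phi$ for $\phi^\pm$ with values in $\Q_p/\Z_p$. Integrality of the measure
says that $\phi(a/p^n)=\alpha^{-n}\phi(0)$ for $p\nmid a$. The Hecke relation
$a_p\phi(0)=2\phi(0)+\sum_{a=1}^{p-1}\phi(a/p)$ then gives $\eta^2\phi(0)=0$,
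where $\eta=\alpha^{-1}-1$. Hence $\phi(a/p^n)=(1+n\eta)\phi(0)$.

Let $o$ be the standard vertex of the tree of $\mathrm{PGL}_2(\Q_p)$. For cusps
$r$ and $s$, define a function on the vertices by
$\Psi_{r,s}(\gamma^{-1}o)=\phi(\gamma s)-\phi(\gamma r)$. Here $\gamma$ runs over
the matrices in $\GL_2^+(\Z[1/p])$ which are upper triangular modulo $N$. Let
$B_0$ and $B_\infty$ be the Busemann functions of the ends $0$ and $\infty$,
vanishing at $o$. Their average is the distance to the apartment joining these
ends. Taking $\gamma$ upper triangular, we find that
\[
\Psi_{\infty,0}=\Xi_0-\Xi_\infty,\qquad
\Xi_0=(1+\tfrac12\eta B_0)\phi(0),\qquad \Xi_\infty=-\tfrac12\eta B_\infty\phi(0).
\]
A unipotent matrix preserves the Busemann function of its fixed end. So the cocycle
$\gamma\mapsto\Psi_{\infty,\gamma\infty}-(\gamma-1)\Xi_\infty$ vanishes on
$\mat1{\Z[1/p]}01$ and on $\mat10{N\Z[1/p]}1$. By Vaserstein's theorem \cite{Vas},
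the group generated by these contains $\Gamma_1(N)$. Evaluating at $o$ gives
$\phi(\gamma\infty)=0$ for $\gamma\in\Gamma_1(N)$.

Thus the homomorphism $\gamma\mapsto\phi(\gamma\infty)$ factors through
$\Gamma_0(N)/\Gamma_1(N)$. For a prime $\ell|N$, the operator $U_\ell$ acts on such
homomorphisms as multiplication by $\ell$. But it annihilates $f^N$.
\end{proof}

\noindent{\it Proof of Proposition \ref{unit}.}
Take $K=\Q$, and choose $i$ so that the $\omega^i$-branch is non-zero modulo $p$.
By \eqref{theta}, the image of $\theta_G$ in $\OO[[\Gamma\times\Gamma]]$ is
$\kappa_G$ times the product of the $\omega^i$- and $\omega^j$-branches. Hence
$\kappa_G\in\OO$.

Let $e_N=\prod_{\ell|N}(1-V_\ell U_\ell)$ be the self-adjoint idempotent which
removes the coefficients not prime to $N$. Put
$u=t_G\,e\,e_N\in\operatorname{End}(J_0(Np))\otimes\Z_p$. This is $t_G(f)$ times
the projector onto $f^*=f^N(z)-\beta f^N(pz)$.

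The cotangent space of the N\'eron model of $J_0(Np)$ over $\Z_p$ consists of the
forms $h$ for which $h$ and $w_ph$ both have integral $q$-expansion. The form of
Lemma \ref{residue} belongs to it. Indeed $U_ph+w_ph$ has level $N$, so
\[
w_pU_ph=p\,(U_ph+w_ph)(pz)-h;
\]
iterating this removes any denominator from $w_p\,eh=w_ph$. Since $a_1(uh)$ is a
unit, $u$ is not divisible by $p$ as an endomorphism. It is therefore non-zero on
$H_1(X_0(Np),\mathbb{F}_p)$.

Choose integral cycles $x$ and $x'$ such that the intersection number
$(ux\cdot x')$ is a unit. The eigenform dual to $f^*$ is $w_pf^*$, and the
bilinear Petersson pairing of the two is
\[
\alpha(1-\beta/\alpha)(1-\alpha^{-2})\langle f^N,f^N\rangle_{\Gamma_0(N)}.
\]
By Riemann's bilinear relation, $(ux\cdot x')$ is $t_G(f)$ times a sum of products
of an even and an odd period of $f^*$, divided by $(2\pi)^2$ times this pairing, up
to a unit. Lemma \ref{symbols} shows that the periods lie in $\Z_p\Omega_\pm$. By
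Proposition \ref{rankin}, the unit $(ux\cdot x')$ is thus an integral multiple of
$\kappa_G$. \hfill$\square$

\section{Non-commutative $p$-adic $L$-functions}\label{section7}

The next result combines a criterion for membership of $K_1$ with the removal of
the unknown constants. The induction on a central commutator follows the pattern
of Oliver \cite{Oli} and of Ritter and Weiss \cite{RW}. We will use the fact that
every irreducible Artin representation of $G$ is induced from a character of a
subgroup containing $A$.

\begin{prop}\label{kone}
Let $\theta$ be a Burnside family of units in the rings $\Acal(V^\ab)$. Suppose
that
\[
\tilde\chi(\theta_V)=\kappa_V\,\mathcal{X}(\Ind_V^G\chi)\quad\text{for all }V
\text{ and }\chi,
\]
where $\mathcal{X}$ is multiplicative on direct sums, the $\kappa_V$ are constants
and $\kappa_G\in\OO^\times$. Then there is $y\in\Acal(G)^\times$ with
$\mathcal{X}(\rho)=\det\tilde\rho(y)$ for all $\rho$, and $(\kappa_V)$ is an
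invertible constant Burnside family.
\end{prop}

\begin{lemma}\label{exp}
If $G$ is not abelian, it contains a central commutator $z$ of order $p$ with the
following property. For each $\ell\in(1-z)\Acal(G)$ there is $y\in1+(1-z)\Acal(G)$
such that $\log\det\tilde\rho(y)=\tr\tilde\rho(\ell)$ for all $\rho$.
\end{lemma}

\begin{proof}
For a given $z$, let $\mathcal{Z}$ be the $R$-span of the $g\in G$ which are
conjugate to $zg$. All traces vanish on $(1-z)\mathcal{Z}$. We first choose $z$ so
that $\mathcal{Z}$ surjects onto $k((\Gamma))/\{x-x^p\}$.

Let $H$ be the finite kernel of $G\to\Gamma$, and let $\gamma$ lift a generator of
$\Gamma$. As $H$ is not central, there is $a\in H$ whose image modulo the centre of
$G$ is central of order $p$. The map $g\mapsto[a,g]$ is then a homomorphism into
the $p$-torsion of the centre. If $[a,h]\ne1$ for some $h\in H$, take $z=[a,h]$.
Then $\mathcal{Z}$ contains all $\gamma^{pr}h$, so its image contains all $p$-th
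powers, which is enough. Otherwise take $z=[a,\gamma]$. Then $\mathcal{Z}$ contains
$a$, and $\gamma^r$ for $p\nmid r$. The iterated $p$-th powers of its image span
$k((\Gamma))$ additively, which is again enough.

The series $\log$ converges on $1+(1-z)\Acal(G)$, and $\exp$ converges on
$(1-z)^2\Acal(G)$. We have $p(1-z)\in(1-z)^2\Z_p[z]$ and
\[
\log(1+(1-z)u)\equiv(1-z)(u-u^p)\mod(1-z)^2 .
\]
Write $\ell=(1-z)\ell_0$. After altering $\ell_0$ by an element of $\mathcal{Z}$,
the equation $u-u^p=\ell_0$ has a root in $k((\Gamma))$. This field is purely
inseparable over $R/p$, so the root lies in the residue field of the commutative
local ring $R[\ell_0]$. It lifts to that ring by Hensel's lemma. Now multiply
$1+(1-z)u$ by the exponential of the remaining error.
\end{proof}

\noindent{\it Proof of Proposition \ref{kone}.}
It suffices to find $y$, for then $\kappa=\theta/\Det(y)$ is Burnside by Lemma
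\ref{burnside}. We may therefore enlarge $A$ to contain the centre. We use
induction on $\#[G,G]$. If $G$ is abelian, take $y=\theta_G/\kappa_G$.

Otherwise choose $z$ as in Lemma \ref{exp}. Apply the inductive hypothesis to
$G/\langle z\rangle$, and lift the resulting unit to $y_0\in\Acal(G)^\times$. The
hypothesis also shows that $\kappa$ is an invertible constant Burnside family.
Hence
\[
x=\theta/(\kappa\,\Det y_0)
\]
is Burnside, and it becomes $1$ modulo $z$. Write $x-1=\sum[W,u_W]$. By Lemma
\ref{burnside}(i) for $G/\langle z\rangle$, we may take
$u_W\in(1-z)\Acal(W^\ab)$. Every transfer to a proper subgroup kills $1-z$, so
\begin{equation}\label{shape}
x_V\in1+(1-z)\tr_{N(V)/V}\Acal(V^\ab).
\end{equation}
The traces form a closed ideal in the invariants. Consequently
$\log x_V=(1-z)\tr_{N(V)/V}(\ell_V)$ for some $\ell_V$.

For each conjugacy class of subgroups $V$ with $V/A$ cyclic, take the part of
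$\ell_V$ supported on generators of $V/A$, and lift it to $\Acal(V)$ with the same
support. Let $\ell$ be $1-z$ times the sum of these lifts. Let $\Res_V$ be the
additive trace to $\Acal(V^\ab)$; it sends $g$ to the sum of those conjugates
$sgs^{-1}$, for $s\in V\backslash G$, which lie in $V$. Put
$\delta_V=\log x_V-\Res_V\ell$. Then $\tilde\chi(\delta_V)=\delta(\Ind\chi)$ for an
additive function $\delta$ on representations.

We claim that $\delta_V=0$ when $V/A$ is cyclic. By construction $\delta_V$
vanishes on the generators of $V/A$, so $\delta_A=0$. For larger $V$, it is
supported on the subgroup $V'\ge A$ of index $p$. Summing over the twists of $\chi$
by characters of $V/V'$ gives
$p\,\tilde\chi(\delta_V)=\delta(\Ind_{V'}^G\chi)$, which vanishes by induction.
By Artin's induction theorem for $Q$, the representations induced from characters
of these $V$ span the rational representation ring of $G$. So $\delta=0$.

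Let $y_1$ be given by Lemma \ref{exp} for $\ell$. The family $x'=x/\Det y_1$ has
logarithm zero, and it again satisfies \eqref{shape}. For $V\ne G$ we have
$N(V)\ne V$, so the traces lie in the maximal ideal. Each $\tilde\chi(x'_V)$ thus
lies in the disc on which $\log$ is injective, and $x_V'=1$. Also $x'_G=1$, since
$z$ is a commutator. So $y=y_0y_1$ has the required property. \hfill$\square$

\medskip
\noindent{\it Proof of Theorem \ref{theorem1}.}
We first determine the constants. Apply \eqref{theta} with $K=\Q$, with $M$ the
cyclotomic $\Z_p$-extension of $L$, and with an even exponent $i_0$ whose branch is
non-zero modulo $p$. Push the family forward by the multiplication map
$V^\ab\times V^\ab\to V^\ab$. Its values are
$\kappa_V\Lcal(\omega^{i_0}\rho)\Lcal(\omega^j\rho)$, with $\rho=\Ind\chi$. By
Proposition \ref{unit} and Lemma \ref{burnside}(ii), it consists of units. So
Proposition \ref{kone} applies, with $\mathcal{X}(\rho)$ the power series which
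interpolates $\Lcal(\omega^{i_0}\rho\psi)\Lcal(\omega^j\rho\psi)$ over the
characters $\psi$ of $\Gamma$. Hence $(\kappa_V)$ is an invertible constant Burnside
family.

Now return to the data of the theorem, using the same $N_0$ and $N$. The family
$\theta/\kappa$ is Burnside. If $K$ is imaginary quadratic, it is the required
family $(\Lcal_V)$.

Let $K=\Q$. Lift the $\omega^j$-branch to $\OO[[G]]$, apply $\Det_V$, and call the
image $\Lcal_V^-\in\OO[[\Gamma]]$. It is non-zero modulo $p$. Specialising the
image of $\theta_V/\kappa_V$ in $\OO[[V^\ab\times\Gamma]]$ at a character $\chi$ of
$V$ gives $\Lcal(\omega^i\Ind\chi)\,\Lcal_V^-$. Comparing a coefficient at which
$\Lcal^-_V$ is a unit, we obtain $\Lcal_V\in\OO[[V^\ab]]$. Next choose an
isomorphism $\iota:\Gamma\to\Gamma_0$. The maps $x\mapsto\iota(\bar x)$ on the
groups $V^\ab$ commute with transfer. So $(\Lcal_V\,\iota\Lcal_V^-)$ and
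$(\iota\Lcal_V^-)$ are Burnside, and the second is invertible. Thus $(\Lcal_V)$ is
Burnside with coefficients in $\Acal$.

In both cases Lemma \ref{burnside}(iii) gives the congruence modulo
$\tr_Q\Acal(A)$. Finally $\tr_Q\Acal(A)\cap\OO[[A]]=\tr_Q\OO[[A]]$, because in a
permutation basis both sides consist of the invariant elements whose coefficients
are divisible by the orders of the stabilisers. \hfill$\square$

\medskip
\noindent{\it Proof of Theorem \ref{theorem2}.}
The Burnside family $(\Lcal_V)$ consists of units, so Proposition \ref{kone}
applies with all constants equal to $1$.

Suppose that $G=H\times\Gamma$, and choose $y'\in\OO[[G]]_{\mathcal{S}}^\times$
close to $y$. The reduced norm of $y/y'$ is close to $1$, and it lies in the centre
of $\OO[[G]]_{\mathcal{S}}[1/p]$. Since $p$ is odd, $\OO[1/p][H]$ is a product of
matrix algebras over fields. Using diagonal matrices, we see that this central
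element is the reduced norm of an element of $1+p\,\OO[[G]]_{\mathcal{S}}$. We
multiply $y'$ by that element. \hfill$\square$

\section{False Tate Curve Congruences}\label{section8}

We now prove Theorem \ref{theorem3}. Let $p=3$, $K=K_1$, $L=K_n^+$ and
$M=\Q(\mu_{p^\infty},\sqrt[p^n]{\Delta})$, so that $G=\Z/p^n\Z\rtimes U^{(1)}$. Let
$V_j$ be the subgroup fixing $K_j$, and take $A=V_n$ and $i=0$. There is only one
branch of each parity, so the hypothesis of Theorem \ref{theorem2} holds. Let $y$
be the unit it provides.

Let $a_0$ be the Mazur--Swinnerton-Dyer measure. For $1\le j\le n$, let $a_j$ be the
image of $\Lcal_{V_j}=\Det_{V_j}(y)$ under $g\mapsto\chi_j(g)\bar g$. The image
under $g\mapsto\bar g$ is $N_{0,j}(a_0)$, by the Artin formalism.

We check that $a_j$ has coefficients in $\Z_p$. The conjugates of $\chi_j$ all have
the same induction to $\Q$, so its coefficients lie in $\OO$. Complex conjugation
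inverts $\chi_j$, so for the characters $\chi_j\psi$ and $\psi$, the character
$\nu$ is unramified outside $p$. The Frobenius of $\OO$ then merely permutes the
terms \eqref{summand}, through $u\mapsto u/p$. Hence $\kappa_{V_j}a_j$ and
$\kappa_{V_j}N_{0,j}(a_0)$ are both fixed by Frobenius, and so is $a_j$.

Put $b_j=a_j/N_{0,j}(a_0)$, which is congruent to $1$ modulo $p$, and put $b_0=1$.
What remains is Kato's computation \cite{Kato}, which we repeat for our
coefficient ring. The $b_j$ do not change if $y$ is multiplied by a unit of
$\Acal(U^{(1)})$, so we may assume that $y$ maps to $1$ in that ring. Let $\Phi$ be
the Frobenius-semilinear map induced by $g\mapsto g^p$ on $\Acal(G)$ modulo
additive commutators. By the integral logarithm theorem of Oliver and Taylor, as
extended to $\Acal(G)$ in \cite{RW3}, the element
\[
\ell=\log y-p^{-1}\Phi(\log y)
\]
is integral. Put $\tau_j=(\tilde\chi_j-\tilde{\mathbf{1}})\circ\Res_{V_j}$ and
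$\tau_0=0$, so that $\log b_j=\tau_j(\log y)$. Let $h\in\Z/p^n\Z$ and
$\gamma\in U^{(1)}$. Then $\tau_j(h\gamma)=0$ unless $\gamma\in U^{(j)}$, and in
that case
\[
\tau_j(h\gamma)=p^{j-1}\big(\chi_j(h)\mathbf{1}_{p^{j-1}|h}-1\big)\gamma .
\]
It follows that $\tau_j\Phi=p\,\varphi\,\tau_{j-1}$, where $\varphi$ acts on $\OO$
by Frobenius and fixes $\mu_p$. Therefore
$\log(b_j/\varphi b_{j-1})=\tau_j(\ell)$.

The logarithm of Kato's product is thus the image of $\ell$ under
$\sum_jp^j\Tr_{j,n}\tau_j$, where $\Tr_{j,n}$ is the trace corresponding to
$N_{j,n}$. This linear map kills $h\gamma$ unless $\gamma\in U^{(n)}$, and then
sends it to
\[
p^n\sum_{j=1}^np^{j-1}\big(\chi_j(h)\mathbf{1}_{p^{j-1}|h}-1\big)\,\gamma .
\]
The product has coefficients in $\Z_p$, so we may average over the Galois
conjugates of the $\chi_j$. The average of the last expression is
\[
\frac{p^{2n}}{p-1}\,(\mathbf{1}_{h=0}-1)\,\gamma .
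\]
So the logarithm of the product is divisible by $p^{2n}$. The product is congruent
to $1$ modulo $p$, and Theorem \ref{theorem3} follows.

\medskip\noindent
{\bf Remark:} For $p\ge5$, the real fields in the false Tate curve tower are
$p$-extensions of $\Q(\mu_p)^+$ and not of $\Q$. To treat them one would need the
analogue of Proposition \ref{unit} over $\Q(\mu_p)^+$. Our proof of that
proposition uses the modular curve, and we have not extended it.

\section{Examples over $\Q$}\label{section9}

A curve with good reduction at $3$ and a rational $3$-isogeny is ordinary at $3$.
So Theorem \ref{theorem3} applies to every such curve and every $\Delta$, and
Theorem \ref{theorem2} applies to it over every Galois $3$-extension of $\Q$. The
curves of conductors $14$ and $19$ are examples.

For $E=X_1(11)$ and $p=5$, the value $L(E,1)$ is $1/25$ times the real N\'eron
period, and $\ord_5(1-\alpha^{-1})=1$. So the trivial branch of the primitive
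$5$-adic $L$-function is a unit. The other even branches are integral for the same
period \cite{Wu}, and removing Euler factors does not change $\mu$-invariants. We
may therefore take $\Omega_+$ to be the N\'eron period, and Theorem \ref{theorem2}
applies with $i=0$.

In particular, let $\rho$ be any Artin representation over $\Q$ whose image is a
$5$-group. The power series $\det\tilde\rho(y)$ is congruent, modulo the maximal
ideal of $\overline{\Z}_5$, to the $(\dim\rho)$-th power of the trivial branch. So
it has $\mu$-invariant zero, and $L(X_1(11),\rho\otimes\psi,1)\ne0$ for all but
finitely many characters $\psi$ of $\Gamma$.

\end{document}
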